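# Poincaré–Einstein fillings of spherical space forms with no Killing fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every binary dihedral group $\Gamma$ of large order, we construct two simply connected Poincaré–Einstein 4-manifolds whose conformal infinity is the round metric on $S^3/\Gamma$ and which have no Killing fields, even locally. Isometry extension therefore fails in dimension four for homogeneous boundaries of constant positive curvature. The metrics are built from a ring of Taub–NUT centres around an oppositely oriented Atiyah–Hitchin manifold. The negative mass of the latter repels the ring, and this balances the effect of the negative Einstein constant.

## 1. Introduction and conclusion

### 1.1. First statement of the main result

Let $M$ be the interior of a compact manifold with boundary. An Einstein metric $g$ on $M$ is *Poincaré–Einstein* if $\Omega^2g$ extends to a $C^2$ metric on $\overline M$ for a boundary defining function $\Omega$. The conformal class induced on $\partial M$ is its *conformal infinity*. The isometry extension problem asks whether the continuous symmetries of the conformal infinity are inherited by $g$.

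Let $\Gamma_k\subset Sp(1)$ be the binary dihedral group of order $4k$, acting on $S^3$ from the right. Left multiplication gives a transitive isometric action of $SO(3)$ on the round quotient $S^3/\Gamma_k$.

**Theorem 1.1.** *For every sufficiently large $k$, the round metric on $S^3/\Gamma_k$ is the conformal infinity of two simply connected Poincaré–Einstein 4-manifolds, with $b_2=k-2$ and $b_2=k$. Each has finite isometry group, and neither has a non-zero Killing field on any open set.*

Every element of $SO(3)$ extends to a diffeomorphism of $\overline M$, by which we can pull back the metric. Two such pull-backs are isometric relative to the boundary only if the rotations differ by the boundary value of an isometry. This gives:

**Corollary 1.2.** *On each of these manifolds there is a three-parameter family of Poincaré–Einstein metrics with round conformal infinity, distinct modulo diffeomorphisms fixing the boundary.*

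### 1.2. Motivation

Isometry extension is the natural route to uniqueness theorems for Einstein fillings, since for a homogeneous boundary it reduces the problem to ordinary differential equations. It holds for the round sphere, whose only filling is hyperbolic space [17]. Anderson and Herzlich [1, Theorem 1.3] stated it for every connected group of boundary isometries, assuming only that $\pi_1(M,\partial M)=0$. Recently Delay [7] has constructed Poincaré–Einstein metrics with boundary Killing fields that do not extend.

Theorem 1.1 concerns the setting closest to that of the rigidity theorem. The dimension is four, the filling is simply connected, and the boundary is homogeneous and locally isometric to the round sphere. We know of no earlier counterexample whose boundary is a spherical space form, and of none in dimension four with boundary of positive Yamabe type. The theorem contradicts [1, Theorem 1.3], but has no bearing on the unique continuation results of that paper.

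### 1.3. A Gibbons–Hawking Ansatz with two potentials

Let $U$ be harmonic and $V$ positive on a domain in $\mathbb R^3$. On a circle bundle with connection $\alpha$, put
$$g(V,U)=V|dx|^2+V^{-1}\alpha^2,\qquad d\alpha=*dU .$$
For $V=\pm U$ this is the hyperKähler metric of Gibbons and Hawking [10], and the sign determines its orientation. In general, in the obvious orthonormal frame with $e_0$ vertical, the Kaluza–Klein formulae give
$$
\begin{aligned}
V\,\mathrm{Ric}_{00}&=\frac{\Delta V}{2V}-\frac{|\partial V|^2-|\partial U|^2}{2V^2},\qquad
V\,\mathrm{Ric}_{0i}=\pm\frac{(\partial V\times\partial U)_i}{V^2},\\
V\,\mathrm{Ric}_{ij}&=-\frac{V_iV_j-U_iU_j}{2V^2}-V\,\mathrm{Ric}_{00}\,\delta_{ij}.
\end{aligned}\tag{1.1}
$$
All derivatives here are euclidean, and our Laplacians are non-positive. The quadratic terms are bilinear in $\partial(V+U)$ and $\partial(V-U)$, so only centres of opposite orientation interact.

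### 1.4. The Atiyah–Hitchin manifolds

Let $Z_0$ be the moduli space of centred 2-monopoles and $Z_1$ its double cover. They retract onto $\mathbb{RP}^2$ and $S^2$ respectively. Throughout, $Z$ denotes either one, and
$$\nu=4\ \text{ for }Z_0,\qquad \nu=2\ \text{ for }Z_1 .$$
We use the following facts from [2, 11]; see also [18, §1.4].

The manifold $Z$ is complete and hyperKähler. It has an isometric $SO(3)$-action of cohomogeneity one which rotates the Kähler forms. Its end is the quotient of a circle bundle over $\{|y|\ge R_0\}\subset\mathbb R^3$ by an involution $\iota$, which covers $y\mapsto -y$, reverses the fibres and commutes with $SO(3)$. After scaling, the metric on the end is the Gibbons–Hawking metric with fibre period $2\pi$ and potential
$$1-\frac{\nu}{2|y|},$$
up to an error which decays exponentially with all derivatives. The covering $Z_1\to Z_0$ is two-to-one on fibres.

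Every Killing field of $Z$ comes from $SO(3)$. Indeed $Z$ is not homogeneous, so Killing fields are tangent to the $SO(3)$-orbits. A generic orbit carries a left-invariant metric with three distinct axes, whose isometry group is three-dimensional.

We write $\mathrm{TN}$ for Taub–NUT space, with potential $1+1/(2|y|)$.

### 1.5. Improved statement of Theorem 1.1

Put $N=2k$ and $n=N-\nu$. Let $P=\{p_1,\dots,p_n\}$ be the vertices of a regular polygon inscribed in the unit circle $S$ of the plane $x_3=0$, with $p_1=(1,0,0)$. Since $n$ is even, $P=-P$. The rotational symmetry group $G\subset SO(3)$ of $P$ contains the four-group $G_0$ of diagonal rotations.

Fix a cut-off function $\chi(t)$ equal to $1$ for $t\le1$ and to $0$ for $t\ge2$. Set
$$A=\frac1{2N}\sum_j\frac1{|x-p_j|},\qquad B=\frac{\nu}{2N|x|},\qquad U=A+B,\qquad V=U-2\chi(4|x|)B. \tag{1.2}$$
We take fibres of period $2\pi/N$. The metric $g(V,U)$ closes up smoothly over each $p_j$ on adding a point, called a *nut*. Near $0$ we have $V=A-B$, which leaves a hole. After division by $\iota$, this hole can be filled by $Z$ with its orientation reversed. Call the resulting manifold $Y$.

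**Theorem 1.3.** *For large $N$ there are a number $\varepsilon=(2\nu+o(1))/N$ and a $G$-invariant Poincaré–Einstein metric $g$, on a manifold diffeomorphic to $Y$, with $\mathrm{Ric}(g)=-3\varepsilon g$ and round conformal infinity $S^3/\Gamma_k$. As $N\to\infty$, suitable rescalings of $g$ converge to $\mathrm{TN}$ at each nut and to $Z$ at the origin. The metric has no local Killing fields.*

### 1.6. Further background

Filling a negative pole with the Atiyah–Hitchin manifold was proposed by Sen [20], and carried out by Foscolo [8] and by Schroers and Singer [18]. There all the pieces have the same orientation and the result is hyperKähler. The interaction of oppositely oriented Eguchi–Hanson spaces was studied by Brendle and Kapouleas [6].

Biquard [5] found the obstruction to gluing an ALE space into an Einstein orbifold. It does not vanish for hyperbolic orbifolds; see also Ozuch [16]. We meet the same obstruction, along the deformation which rescales the ALE space. We cancel it against the interaction with $Z$. Our small parameter is $1/k$, and for each $k$ the ring has a definite size.

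### 1.7. Plan

In §2 we fix the gauge and study the linearized equation on hyperKähler spaces. The approximate solution is constructed in §3. The linear theory, which must be nearly uniform in the number of nuts, is in §4. In §5 we solve the equation modulo one obstruction, remove the obstruction by choosing $\varepsilon$, and exclude Killing fields. Elementary estimates are collected in the appendix.

Constants $c,C$ are positive and independent of $N$. We write $a\lesssim b$ if $a\le C_\delta N^\delta b$ for every $\delta>0$. In particular, powers of $\log N$ are absorbed.

## 2. The Einstein operator

### 2.1. Perturbative formulation

We use the Bianchi gauge, as in [4]. Given a background metric $b$ and a symmetric 2-tensor $h$, put
$$g=b+h,\qquad W=(\tfrac12d\,\mathrm{tr}_bh-\mathrm{div}_bh)^\sharp,\qquad \Phi(h)=\mathrm{Ric}(g)+3\varepsilon g+\tfrac12\mathcal L_Wg .$$
With $E=\mathrm{Ric}(b)+3\varepsilon b$ and $L=\nabla^*\nabla-2\mathring R$,
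$$\Phi(h)=E+\tfrac12Lh+E*h+Q(h). \tag{2.1}$$
Here $*$ denotes a contraction. The remainder $Q(h)$ is a sum of terms $h*\nabla^2h$, $\nabla h*\nabla h$ and $\mathrm{Rm}*h*h$, with coefficients smooth in $h$.

**Lemma 2.1.** *If $\varepsilon>0$, $\Phi(h)=0$ and $|W|\to0$ at infinity, then $W=0$, so $g$ is Einstein.*

*Proof.* The contracted Bianchi identity for $g$ gives $\Delta W+\mathrm{Ric}(W)=0$. Hence
$$\tfrac12\Delta|W|^2=|\nabla W|^2+3\varepsilon|W|^2+\tfrac12W(|W|^2),$$
and $|W|^2$ cannot have a positive maximum. ∎

### 2.2. HyperKähler backgrounds

Put $\mathcal E(h)=\int\big(|\nabla h|^2-2\langle\mathring Rh,h\rangle\big)$. On a hyperKähler 4-manifold with Kähler forms $\omega_i$, write $h=\phi\,b+\sum\omega_i\circ\eta_i$ with $\eta_i$ anti-self-dual. Then $L$ acts on $\phi$ and on each $\eta_i$ as the Hodge Laplacian [3, Chapter 12]. So for compactly supported $h$,
$$\mathcal E(h)=\|\mathcal Dh\|_{L^2}^2,\qquad \mathcal Dh=(d\phi,d\eta_1,d\eta_2,d\eta_3), \tag{2.2}$$
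with suitable constant weights on the components. For a cut-off function $\theta$ it follows that
$$\mathcal E(\theta h)\le 2\|\theta\,\mathcal Dh\|_{L^2}^2+C\big\||d\theta|\,h\big\|_{L^2}^2 . \tag{2.3}$$

For $g(U,U)$, the Kähler forms are $dx_i\wedge\alpha+U*dx_i$. A circle-invariant anti-self-dual form is $\eta=\alpha\wedge\beta+U*\beta$, where $\beta$ is a 1-form on the base. We have $d\eta=-\alpha\wedge d\beta+U^{-1}d(U^2*\beta)$, and therefore
$$|\eta|^2=2|\beta|^2,\qquad U|d\eta|^2=|\mathrm{curl}\,\beta|^2+|\mathrm{div}\,\beta+2\beta\cdot\partial\log U|^2 . \tag{2.4}$$

**Lemma 2.2.** *Suppose that $\mathcal Dh=0$ and $\int(1+|y|)^{-2}|h|^2<\infty$.*

*(a) On $\mathrm{TN}$, $h=\nabla^2(v\cdot y)$ for a unique $v\in\mathbb R^3$.*

*(b) On $Z$, if $h$ is $G_0$-invariant then $h=0$.*

*Proof.* The function $\phi$ is constant, hence zero. Each $\eta=\eta_i$ is harmonic. Interior estimates on balls of radius comparable to $|y|$, with the fibres unwrapped, show that $\eta\to0$ at infinity.

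The refined Kato inequality $|d|\eta||^2\le\frac23|\nabla\eta|^2$ [19] and the Weitzenböck formula give $\Delta|\eta|^{1/2}\ge-C|y|^{-3}|\eta|^{1/2}$. For large $|y|$, both $|y|^{-7/8}$ and $1+|y|^{-7/8}$ are supersolutions of this inequality. By the maximum principle $|\eta|\le C|y|^{-7/4}$, so $\eta\in L^2$.

By Hitchin [12], the space of $L^2$ harmonic forms is one-dimensional on $\mathrm{TN}$ and on $Z_1$. It is therefore at most one-dimensional on $Z_0$. On $Z$, the solutions $h$ thus form either the zero representation or the standard representation of $SO(3)$. This proves (b).

On $\mathrm{TN}$ the solutions form a three-dimensional space. The function $v\cdot y$ is harmonic, so its Hessian is annihilated by $L$. This Hessian decays like $|y|^{-2}$, so integration by parts shows that it is annihilated by $\mathcal D$. It is non-zero for $v\ne0$, because $\mathrm{TN}$ has no parallel vector field. This proves (a). ∎

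**Corollary 2.3.** *For compactly supported $G_0$-invariant $h$ on $Z$,*
$$\int\big(|\nabla h|^2+(1+|y|)^{-2}|h|^2\big)\le C\,\mathcal E(h).$$

*Proof.* The curvature is $O(|y|^{-3})$. Hardy's inequality on the end and (2.3) give the estimate with an extra term $C\int|h|^2$, taken over a compact set. If that term could not be dropped, Rellich's theorem would produce a non-zero solution contradicting Lemma 2.2(b). ∎

## 3. Initial approximation

### 3.1. The space $Y$

Put $a=A(0)=n/2N$ and $y=Na\,x$. Since $A$ is even, $A=a+O(|x|^2)$ near $0$. There we write $\alpha=\alpha_B+\alpha_A$, where $\alpha_B$ is the $SO(3)$-invariant connection with curvature $*dB$, and $\alpha_A=O(|x|^2)$ is the radial primitive of $*dA$.

The metric $g_*=g(a-B,B)$ is $(aN^2)^{-1}$ times the asymptotic model of $Z$, with the fibres reversed. Let $g_Z$ be the metric of $Z$ scaled by the same factor. On the end, $g_Z=g_*+e$ with $e$ exponentially small in $|y|$. Put $\zeta=1-\chi(|y|/R_0)$, extended by zero to the core of $Z$, and define
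$$g_0=g_Z+\zeta\,\big(g(V,U)-g_*\big)-\big(1-\chi(N^{3/4}|x|)\big)e\qquad(|x|\le\tfrac14).$$
This equals $g(V,U)$ for $|x|\ge2N^{-3/4}$, and we extend it as such.

The actions of $G$ and $\iota$ near the origin respectively preserve and reverse $\alpha$. They extend uniquely to the whole bundle with this property, because $\mathbb R^3\setminus(P\cup\{0\})$ is simply connected. We obtain a complete manifold $(Y,g_0)$ with an isometric $G$-action. **From now on all tensors on $Y$ are $G$-invariant.** The core of $Z$ counts as part of every set $\{|x|\le t\}$ that we use, and $|x|$ is read as $0$ there.

The function $|x|$ has a non-degenerate critical point of index 2 at each nut. So $Y$ is obtained from $Z$ by attaching $n/2$ two-handles along fibres. The fibre generates $\pi_1(Z)$, so $Y$ is simply connected. Its second Betti number is $k-2$ for $Z_0$ and $k$ for $Z_1$.

At infinity, $U=1/(2|x|)+O(|x|^{-3})$. The leading term gives the flat metric $g_\infty$ on $\mathbb R^4/\mathbb Z_N$, with radial coordinate $r=\sqrt{2|x|}$. On this cone $\iota$ is right multiplication by a unit quaternion orthogonal to $\mathbb C$. In radial gauge, the end of $Y$ is thus identified equivariantly with the end of $\mathbb R^4/\Gamma_k$.

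Let $\rho=\mathrm{dist}(x,P)$. Let $\Lambda$ be the value of $U-1/(2N\rho)$ at a point of $P$, and put $\rho_0=1/(N\Lambda)$. By Lemma A.1, $\Lambda\asymp\log N$. In the coordinate $y=(x-p_1)/\rho_0$, the metrics $N^2\Lambda\,g_0$ converge smoothly to $\mathrm{TN}$.

**Notation 3.1.** We use the following scale $\sigma$ and weight $w$.

| region | $\sigma$ | $w$ |
|---|---|---|
| centre, $\lvert x\rvert\le\frac12$ | $N^{-1}+\lvert x\rvert$ | $\sigma^{-1/2}$ |
| $\mathcal T=\{\frac12\le\lvert x\rvert\le2\}$ | $\rho_0+\rho$ | $1$ |
| end, $r\ge2$ | $r$ | $r^{-2}$ |

For a tensor $T$, the notation $T=O(f)$ means $|\nabla^mT|\le C_mf\sigma^{-m}$ for all $m$. By Lemma A.1 and the limits just described, $\mathrm{Rm}(g_0)=O(\sigma^{-2})$. Balls of radius $c\sigma$, with the fibres unwrapped where they are short, have uniformly bounded geometry after rescaling.

We multiply the Riemannian measure by $N/\pi$ and call the result $dv$. Where the metric is $g(V,U)$, we then have $dv=V\,dx$. Here $dx$ denotes Lebesgue measure on $\mathbb R^3$ combined with averaging over fibres. Brackets $\langle\cdot,\cdot\rangle$ without an integral sign denote the $L^2(dv)$ product. Note that
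$$\int_{\mathcal T}\sigma^{-2}dv\lesssim1,\qquad \int_{\mathcal T}\sigma^{-4}dv\lesssim N^2 . \tag{3.1}$$

Write $g'=g(U,U)$. Then $g_0=g'$ for $|x|\ge\frac12$, and
$$g_0-g_Z=O(\sigma^2)\quad(|x|\le\tfrac14),\qquad g_0-g'=O\big((N\sigma)^{-1}\big)\quad(N^{-2/3}\le|x|\le\tfrac12). \tag{3.2}$$

### 3.2. The scaling deformation

Define
$$u=\frac1N\sum_j|x-p_j|+\frac\nu N\big(1-2\chi(4|x|)\big)|x| .$$
Extend $u$ over the core by replacing it with $u(0)+\zeta\,(u-u(0))$, and put
$$\mathsf o=\nabla^2u-g_0 .$$

**Lemma 3.2.**

*(a) $\mathrm{Ric}(g_0)$ and $\mathrm{tr}\,\mathsf o$ are supported in the centre and are $O((N\sigma)^{-1})$. The tensors $\mathrm{div}\,\mathsf o$ and $L\mathsf o$ are also supported there, and are $O(N^{-1}\sigma^{-2})$ and $O(N^{-1}\sigma^{-3})$ respectively.*

*(b) In the centre, $du=O(\sigma)$ and $\mathsf o=O(1)$. In $\mathcal T$, $du=O(1)$ and $\mathsf o=O(\sigma^{-1})$.*

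*(c) On the end, $g_0-g_\infty=O(r^{-4})$, $u-\frac12r^2=O(r^{-2})$ and $\mathsf o=O(r^{-4})$.*

*(d) In the Taub–NUT limit at $p_1$, the orthonormal components of $N^{-1}\mathsf o$ converge to those of $\frac2\pi\nabla^2y_1$.*

*Proof.* Parts (b) and (c) follow by differentiating the formulae for $u$ and $U$, using (d) near the nuts.

For (d), the gradient of $u-\rho/N$ at $p_1$ is
$$\frac1N\sum_{j\ne1}\frac{p_1-p_j}{|p_1-p_j|}+\frac\nu Np_1\longrightarrow\frac2\pi p_1 .$$
So $(u-u(p_1))/\rho_0\to\frac2\pi y_1$ smoothly on compact subsets of $\mathrm{TN}$. Since $\rho_0N^2\Lambda=N$, (d) follows.

For (a), the Ricci tensor is $O(1)$ where $\zeta\neq1$, by (3.2). Elsewhere in $|x|\le\frac14$, we have $V+U=2A$, $V-U=-2B$ and $\partial A=O(|x|)$. Thus (1.1) gives $\mathrm{Ric}(g(V,U))=O((N\sigma)^{-1})$. Adding $e$ changes this by $O(e^{-c|y|})$, because $g_*$ and $g_*+e$ are both Ricci-flat and $g(V,U)-g_*=O(\sigma^2)$. Cutting off $e$ contributes less than any power of $N^{-1}$, and cutting off $B$ contributes $O(N^{-1})$.

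On invariant functions, the Laplacian of $g(V,U)$ is $V^{-1}$ times the euclidean one. So $\Delta u=4$, apart from the effects of $e$ and the cut-offs, which are estimated in the same way. The remaining claims follow from
$$\mathrm{div}\,\mathsf o=d\,\mathrm{tr}\,\mathsf o+\mathrm{Ric}(\nabla u),\qquad L\mathsf o=-\nabla^2\mathrm{tr}\,\mathsf o+\nabla\mathrm{Ric}*du+\mathrm{Ric}*\nabla^2u+2\,\mathrm{Ric}.\qquad∎$$

The next two integrals determine the Einstein constant.

**Proposition 3.3.** *As $N\to\infty$, $\ \langle\mathsf o,\mathsf o\rangle\to4\pi$ and $N\langle\mathrm{Ric}(g_0),\mathsf o\rangle\to8\pi\nu$.*

*Proof.* By Bochner's formula and Lemma 3.2(a),
$$\langle\mathsf o,\mathsf o\rangle=\int\Delta\big(\tfrac12|du|^2-u\big)\,dv+O(N^{-1}).$$
Put $s=n/N$ and $t=N^{-1}\sum(p_j\cdot x)^2/|x|^2$. At infinity,
$$u=|x|+\frac{s-t}{2|x|}+O(|x|^{-3}),\qquad 2U=\frac1{|x|}+\frac{3t-s}{2|x|^3}+O(|x|^{-5}).$$
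Hence $\frac12|du|^2-u=|\partial u|^2/(2U)-u=-s/|x|+O(|x|^{-3})$. The flux at infinity is $4\pi s$, which tends to $4\pi$.

Next, the contracted Bianchi identity gives
$$\langle\mathrm{Ric},\mathsf o\rangle=\int\mathrm{Scal}\,(\tfrac12\Delta u-1)\,dv=\int\mathrm{Scal}\,dv+O(N^{-2}).$$
The set $\{|x|\le\delta\}$ contributes $O(\delta^2+N^{-2})$ to $N\int\mathrm{Scal}\,dv$. On $\delta\le|x|\le\frac12$, (1.1) gives, uniformly,
$$NV\,\mathrm{Scal}=N\Big(-\frac{\Delta V}V+\frac{|\partial V|^2-|\partial U|^2}{2V^2}\Big)\longrightarrow2\,\mathrm{div}\Big(\frac{\partial f}{A_\infty}\Big),\qquad f=\frac{\nu\,\chi(4|x|)}{2|x|}.$$
Here $A_\infty=\lim A$ is the potential of the uniformly charged circle $S$, and $A_\infty(0)=\frac12$. By the divergence theorem, the integral of the limit tends to $4\pi\nu/A_\infty(0)=8\pi\nu$ as $\delta\to0$. ∎

Put $\xi=\chi(\rho/\rho_0)\,\mathsf o$. By Lemma 3.2(d),
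$$\xi=O(N),\qquad \langle\xi,\xi\rangle\asymp\langle\xi,\mathsf o\rangle\asymp n\cdot N^2\cdot\Lambda\rho_0^3\asymp\Lambda^{-2}. \tag{3.3}$$

### 3.3. The conformally compact background

Let $\varepsilon\in[\nu/N,3\nu/N]$. Use $\chi(8r/\sqrt N)$ to interpolate from $(g_0,u)$ to $(g_\infty,\frac12r^2)$, and call the result $(\tilde g,\tilde u)$. Define
$$\Omega=1-\tfrac12\varepsilon\tilde u,\qquad M=\{\Omega>0\}\subset Y,\qquad g_\varepsilon=\Omega^{-2}\tilde g .$$
Then $M$ is diffeomorphic to $Y$. For $r\ge\sqrt N/4$, $g_\varepsilon$ is the Poincaré metric of curvature $-\varepsilon$ on the ball of radius $2/\sqrt\varepsilon$, divided by $\Gamma_k$.

With $\tilde{\mathsf o}=\tilde\nabla^2\tilde u-\tilde g$, the formula for a conformal change gives
$$E=\mathrm{Ric}(g_\varepsilon)+3\varepsilon g_\varepsilon=\mathrm{Ric}(\tilde g)-\frac\varepsilon\Omega\big(\tilde{\mathsf o}+\tfrac12(\mathrm{tr}\,\tilde{\mathsf o})\tilde g\big)+\frac{3\varepsilon^2}{4\Omega^2}\big(2\tilde u-|d\tilde u|^2\big)\tilde g . \tag{3.4}$$

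Fix a Hölder exponent. Let $|T|_m$ be the scale-invariant Hölder norm with $m$ derivatives on the $g_\varepsilon$-ball of radius $c\sigma$ about a point. Put
$$\|h\|_{(2)}=\sup\frac{|h|_2}{w\,\Omega^{5/2}},\qquad \|F\|_{(0)}=\sup\frac{\sigma^2|F|_0}{w\,\Omega^{5/2}} .$$
On $\{r\le\sqrt N/4\}$ we may equivalently use $g_0$ and omit $\Omega$. The error $E$ is supported in this set, and Lemma 3.2 and (3.4) give
$$\|E\|_{(0)}\le CN^{-1}. \tag{3.5}$$

## 4. Linear theory

### 4.1. The ring

Fix $\gamma\in(0,\frac14)$. Put $q=\rho^{2\gamma-2}$ on $\mathcal T$ and $q=|x|^{-2}$ elsewhere. Let $\mathcal E'$ be the energy of the hyperKähler metric $g'$, computed with the measure $U\,dx$.

**Proposition 4.1.** *For large $N$, if $h$ is compactly supported in $\{|x|\ge N^{-2/3}\}$ and $\langle h,\xi\rangle=0$, then*
$$\int q|h|^2dx\le C_\gamma\,\mathcal E'(h).$$

*Proof.* **Step 1.** We first find $R$ such that
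$$\int q|h|^2dx\le C\,\mathcal E'(h)+C\int_{\mathcal C\cup\mathcal K}q|h|^2dx, \tag{4.1}$$
where $\mathcal C=\{\rho\le R\rho_0\}$ and $\mathcal K=\{R^{-1}\le|x|\le R,\ \rho\ge R^{-1}\}$.

The quantity $|x|^2U|\mathrm{Rm}(g')|$ is small when $|x|$ is large. It is also small when $|x|$ is small and at least $N^{-2/3}$. In these two regions, (4.1) follows from Hardy's inequality (A.3) and (2.3).

By (2.3) again, it remains to treat a tensor $f$ supported in $\{\rho\le\delta\}$, for a small fixed $\delta$. Write $f=\bar f+f^\perp$, where $\bar f$ is the average of $f$ under the circle action. This splitting is orthogonal for every term in (4.1).

For $\bar f$, Lemma A.2 and (2.4) give
$$\int q|\bar f|^2dx\le C\,\mathcal E'(\bar f)+C\int\big(\rho|\partial\log U|\big)^2q|\bar f|^2dx .$$
The factor $\rho|\partial\log U|$ is at most $1$. By (A.1), it is as small as we please outside $\mathcal C$, once $\delta$ is small and $R$ and $N$ are large. That part of the last integral can therefore be absorbed.

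For $f^\perp$, let $K$ be the vertical field with $\alpha(K)=1$. Then $|K|=U^{-1/2}$, $|\nabla K|\le C/(U\rho)$ and $|\mathrm{Rm}|\le C/(U\rho^2)$. A tensor $T$ with zero average satisfies $\|\mathcal L_KT\|\ge N\|T\|$ in $L^2$ of each fibre. On $\{\frac12R\rho_0\le\rho\le\delta\}$ we have $NU\rho\ge cR$. If $T$ is supported in this set, it follows that
$$\mathcal E'(T)\ge(cR^2-C)\int\rho^{-2}|T|^2dx .$$
Apply this to $T=\rho^\gamma\big(1-\chi(2\rho/R\rho_0)\big)f^\perp$, and bound $\mathcal E'(T)$ by (2.3). For large $R$ the error outside $\mathcal C$ is again absorbed. This proves (4.1).

If the proposition fails, there is a sequence $N\to\infty$ with $\int q|h|^2dx=1$ and $\mathcal E'(h)\to0$. By (4.1), a definite part of the first integral lies in $\mathcal C$ or in $\mathcal K$. We exclude both possibilities.

**Step 2.** Suppose that a definite part lies in $\mathcal C$. By symmetry, the nuts contribute equally to each integral. Rescale about $p_1$, and normalize $h$ so that $\int_{|y|\le R}|y|^{2\gamma-2}|h|^2dy=1$.

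The integral of $|y|^{2\gamma-2}|h|^2$ over $\{|y|\le c\Lambda\}$ is then bounded, and $\mathcal Dh\to0$ in $L^2$ there. So $h$ is bounded in $H^1_{\rm loc}$. In smooth coordinates $z$ at the nut, the weight is comparable to $|z|^{4\gamma-2}$, and $H^1$ embeds compactly in this weighted $L^2$ space. A subsequence therefore has a non-zero limit on $\mathrm{TN}$.

By Lemma 2.2(a), the limit is $\nabla^2(v\cdot y)$. Invariance under the half-turn about $p_1$ forces $v$ to be parallel to $p_1$. Then $\langle h,\xi\rangle=0$ and Lemma 3.2(d) force $v=0$, a contradiction.

**Step 3.** Suppose that a definite part lies in $\mathcal K$. By (2.3), $\nabla h$ is bounded in $L^2$ over compact subsets of $\mathbb R^3\setminus S$. The fibres collapse, so $h^\perp\to0$ on $\mathcal K$, and the components of $\bar h$ have a non-zero limit along a subsequence.

The trace of the limit is constant, hence zero. By (2.4), its other components are 1-forms $\beta\in H^1_{\rm loc}(\mathbb R^3\setminus S)$ with
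$$\mathrm{curl}\,\beta=0,\qquad \mathrm{div}(A_\infty^2\beta)=0,\qquad\int q|\beta|^2dx<\infty ,$$
where now $\rho=\mathrm{dist}(x,S)$. We show that $\beta=0$.

The tube $\{\rho\le s\}$ has volume $O(s^2)$, and on it $\|\beta\|_{L^2}\le Cs^{1-\gamma}$. Cutting off at scale $s$ and letting $s\to0$ shows that $\mathrm{curl}\,\beta=0$ across $S$. Thus $\beta=d\psi$ with $\psi\in H^1_{\rm loc}(\mathbb R^3)\subset L^6_{\rm loc}$.

Let $\psi_t$ be the mean of $\psi$ on $\{t\le|x|\le2t\}$. Test the second equation against $\chi(|x|/t)(\psi-\psi_t)$, cut off near $S$ at scale $s$. The error from the latter cut-off is at most
$$C\log^2(1/s)\cdot s^{-1}\cdot s^{1-\gamma}\cdot s^{2/3},$$
which tends to zero with $s$. Since $A_\infty\asymp|x|^{-1}$ at infinity, the Poincaré inequality gives
$$\int_{|x|\le t}A_\infty^2|\beta|^2dx\le C\int_{t\le|x|\le2t}|x|^{-2}|\beta|^2dx\longrightarrow0\qquad(t\to\infty).$$
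So $\beta=0$, a contradiction. ∎

### 4.2. The space $Y$

Put $\|h\|_H^2=\int(|\nabla h|^2+\sigma^{-2}|h|^2)\,dv$. Let $\mathcal E_0$ and $L_0$ be the energy and the operator of $g_0$.

**Proposition 4.2.** *For large $N$, if $h$ is compactly supported and $\langle h,\xi\rangle=0$, then $\|h\|_H^2\lesssim\mathcal E_0(h)$.*

*Proof.* Choose radial functions with $\chi_1^2+\chi_2^2=1$, where $\chi_1$ is supported in $\{|x|\le N^{-1/3}\}$, $\chi_2$ is supported in $\{|x|\ge N^{-2/3}\}$, and $|d\chi_i|\le C/(\sigma\log N)$. Let $I$ be the contribution of the centre to $\|h\|_H^2$. By (3.2),
$$\mathcal E_0(h)=\sum_i\Big(\mathcal E_0(\chi_ih)-\int|d\chi_i|^2|h|^2dv\Big)=\mathcal E_Z(\chi_1h)+\mathcal E'(\chi_2h)+o(1)\,I ,$$
where $\mathcal E_Z$ is the energy of $g_Z$, normalized in the same way.

Apply Corollary 2.3 to $\chi_1h$ and Proposition 4.1 to $\chi_2h$. The gradient of $\chi_2h$ in the centre is then controlled by (2.3). We obtain
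$$I+\int q|\chi_2h|^2dx\le C_\gamma\big(\mathcal E_Z(\chi_1h)+\mathcal E'(\chi_2h)\big).$$
After absorbing $o(1)I$, the left side is at most $C_\gamma\mathcal E_0(h)$.

Outside the centre, $\sigma^{-2}U\le C_\gamma N^{3\gamma}q$. Also $\int|\nabla h|^2dv\le\mathcal E_0(h)+C\int\sigma^{-2}|h|^2dv$. Since $\gamma$ is arbitrarily small, the result follows. ∎

**Proposition 4.3.** *For $F$ supported in $\{r\le\sqrt N/16\}$, there is a solution $(h,\kappa)$ of*
$$L_0h=F+\kappa\xi,\qquad\kappa\in\mathbb R,$$
*which is linear in $F$ and satisfies $|h|_2\lesssim w\|F\|_{(0)}$ on $\{r\le\sqrt N/8\}$.*

*Proof.* Normalize $\|F\|_{(0)}=1$. Then $\|\sigma F\|_{L^2}^2\le C\int w^2\sigma^{-2}dv\lesssim1$. The Lax–Milgram theorem on the subspace $\langle h,\xi\rangle=0$ gives a solution with $\|h\|_H\lesssim1$. Testing against $\xi$ and using (3.3) gives $|\kappa|\lesssim N$, so $\|\kappa\xi\|_{(0)}\lesssim1$.

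By interior estimates on unwrapped balls, it suffices to bound the mean of $|h|^2$ on a ball of radius $c\sigma$. For $|x|\le2$, such a ball has measure $\sigma^3$ up to logarithms.

In the centre, the mean is therefore $\lesssim\sigma^{-1}=w^2$.

In $\mathcal T$, a ball with $\sigma$ small has $\gtrsim\sigma^{-1}$ disjoint images under $G$. So the mean is $\lesssim1=w^2$.

On the end, the ball has measure comparable to $r^4$, which gives $|h|\lesssim r^{-1}$. There $\mathrm{Rm}=O(r^{-6})$, so Kato's inequality gives $-\Delta|h|\lesssim r^{-4}$. For $0<\delta<1$ we have $-\Delta|x|^{\delta-1}\ge c_\delta r^{2\delta-4}$. By the maximum principle, $|h|\lesssim C_\delta r^{2\delta-2}$. Hence $|h|\lesssim r^{-2}$ for $r\le\sqrt N$. ∎

### 4.3. The space $M$

Let $L_\varepsilon$ be the operator of $g_\varepsilon$.

**Theorem 4.4.** *For large $N$ there is a linear map $F\mapsto(h,\kappa)$, depending continuously on $\varepsilon$, such that $L_\varepsilon h=F+\kappa\xi$ on $M$ and $\|h\|_{(2)}\lesssim\|F\|_{(0)}$.*

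*Proof.* We use the following result [4, 13]. On hyperbolic 4-space of curvature $-1$, $L$ is an isomorphism between the Hölder spaces of tensors decaying like $e^{-\delta d}$, for $0<\delta<3$. Its Green kernel is $O(d^{-2})$ near the diagonal and $O(e^{-\delta d})$ away from it.

Let $\|F\|_{(0)}=1$. Apply Proposition 4.3 to $\chi(32r/\sqrt N)F$, and multiply the solution by $\chi(16r/\sqrt N)$ to obtain $h_1$. Put $F'=F+\kappa\xi-L_\varepsilon h_1$. On the support of $h_1$ we have $g_\varepsilon-g_0=O((1+r^2)/N)$. Hence
$$\|\chi(r/4)F'\|_{(0)}\lesssim N^{-1},\qquad |F'|_0\lesssim N^{-1}r^{-2}\Omega^{5/2}\quad(r\ge2).$$

Regard $(1-\chi(r/4))F'$ as an invariant tensor on the Poincaré ball of curvature $-\varepsilon$, and invert $L$ there. Rescale to curvature $-1$, and let $d$ be the distance from the origin. For $d\le1$ the right-hand side is $\lesssim N^{-1}(d+N^{-1/2})^{-2}$, and convolution with the Green kernel loses only a logarithm. For $d\ge1$ we use the isomorphism with $\delta=\frac52$. So the solution is $\lesssim N^{-1}\Omega^{5/2}$. Schauder estimates give the same bound for its norm $|\cdot|_2$ on $\{r\ge2\}$.

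Multiply this solution by $1-\chi(r/2)$ to obtain $h_2$. Since $N^{-1}\le Cw$ on $M$, we have $\|h_2\|_{(2)}\lesssim1$. The last cut-off produces an error $\lesssim N^{-1}$ in $\{2\le r\le4\}$. The metric $g_\varepsilon$ differs from the Poincaré metric by $O(r^{-4})$, and only for $r\le\sqrt N/4$. This produces an error $\lesssim N^{-1}r^{-6}$. Therefore
$$\|L_\varepsilon(h_1+h_2)-F-\kappa\xi\|_{(0)}\lesssim N^{-1},$$
and a Neumann series gives an exact solution.

Finally, identify the manifolds $M$ for different $\varepsilon$ by radial diffeomorphisms which are the identity for $r\le\sqrt N/4$ and dilations near the boundary. Every step above is then continuous in $\varepsilon$. ∎

## 5. Completion of proof

### 5.1. Solution modulo the obstruction

We apply §2.1 with background $g_\varepsilon$.

**Proposition 5.1.** *For large $N$ and each $\varepsilon\in[\nu/N,3\nu/N]$, there is a smooth solution of $\Phi(h)=\kappa\xi$ with $\|h\|_{(2)}\lesssim N^{-1}$. The number $\kappa$ depends continuously on $\varepsilon$.*

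*Proof.* We have $\sup w\le CN^{1/2}$. So on the ball $\|h\|_{(2)}\le N^{-3/4}$, the map $h\mapsto E*h+Q(h)$ has Lipschitz constant at most $CN^{-1/4}$ from $\|\cdot\|_{(2)}$ to $\|\cdot\|_{(0)}$. By (2.1), (3.5) and Theorem 4.4, the contraction principle gives the solution and its continuous dependence on $\varepsilon$. Smoothness follows from ellipticity. ∎

### 5.2. Computation of the obstruction

We find $\kappa$ by pairing the equation with $\mathsf o$. Near the ring, a direct bound on the quadratic terms gives $N^{-2}\int_{\mathcal T}\sigma^{-3}dv$, which is of order $N^{-1}$ up to logarithms. This is as large as the main terms, and we use the Bianchi identity to improve it.

**Proposition 5.2.** *Uniformly in $\varepsilon$,*
$$(1+o(1))\,\langle\xi,\mathsf o\rangle\,\kappa=\frac{8\pi\nu}N-4\pi\varepsilon+o(N^{-1}).$$

*Proof.* We work on $\{r\le2N^{1/4}\}$, using $g_0$ for norms and derivatives. Write
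$$g=g_\varepsilon+h=g_0+\varphi,\qquad \varphi=\varepsilon u\,g_0+\varphi' .$$
Then
$$|\varphi|_2\lesssim\frac{w+r^2}N,\qquad|\varphi'|_2\lesssim\frac wN+\frac{r^4}{N^2},\qquad|W|_1\lesssim\frac w{N\sigma}. \tag{5.1}$$
Let $\mathrm{Ric}'$ be the linearization of the Ricci tensor at $g_0$, and put $\mathcal Q=\mathrm{Ric}(g)-\mathrm{Ric}(g_0)-\mathrm{Ric}'(\varphi)$. Since $\mathrm{Ric}'(ug_0)=-\nabla^2u-\frac12(\Delta u)g_0$, the equation reads
$$
\begin{aligned}
\kappa\xi={}&\big[\mathrm{Ric}(g_0)-\varepsilon\,\mathsf o-\tfrac12\varepsilon(\mathrm{tr}\,\mathsf o)g_0\big]
+\big[\mathrm{Ric}'(\varphi')+\tfrac12\mathcal L_Wg_0\big]\\
&+\big[\mathcal Q+\tfrac12\mathcal L_W\varphi+3\varepsilon\varphi\big].
\end{aligned}\tag{5.2}
$$
Pair this with $\chi(r/N^{1/4})\,\mathsf o$. By Proposition 3.3 and Lemma 3.2, the first bracket gives $8\pi\nu/N-4\pi\varepsilon+o(N^{-1})$.

In the second bracket, integrate by parts. Outside the centre, $\mathsf o$ is trace-free, divergence-free and annihilated by $L_0$. So only the centre and the cut-off region contribute. By Lemma 3.2(a), the centre gives $\lesssim N^{-2}\int\sigma^{-7/2}dv\lesssim N^{-3/2}$. The cut-off region gives $\lesssim N^{-1}r^{-6}r^4$ with $r=N^{1/4}$, which is also $N^{-3/2}$.

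The third bracket is pointwise $\lesssim N^{-2}(w+r^2)^2\sigma^{-2}$. Fix cut-off functions $\theta,\theta_1$ of the distance to $S$, supported where that distance is less than $\frac14$, with $\theta=1$ near $S$ and $\theta_1=1$ on $\operatorname{supp}\theta$. The part of the pairing weighted by $1-\theta$ is $\lesssim N^{-3/2}$. Also $|\langle\varepsilon\varphi,\theta\mathsf o\rangle|\lesssim N^{-2}$. In view of (3.3), it remains to show that
$$\big|\langle\mathcal Q+\tfrac12\mathcal L_W\varphi,\ \theta\mathsf o\rangle\big|\lesssim N^{-1}\big(N^{-1}+|\kappa|\big). \tag{5.3}$$

For a vector field $X$ supported in $\mathcal T$, put $\mathcal B_gX=\frac12\mathcal L_Xg-\frac12(\mathrm{div}_gX)g$, and write $\mathcal B_0=\mathcal B_{g_0}$. The contracted Bianchi identity and its linearization at the Ricci-flat metric $g_0$ give
$$\int\langle\mathrm{Ric}(g),\mathcal B_gX\rangle_g\,dv_g=0,\qquad\langle\mathrm{Ric}'(\varphi),\mathcal B_0X\rangle=0. \tag{5.4}$$

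We first improve the estimate for $W$. Integration by parts gives $\langle\mathcal L_Wg_0,\mathcal B_0X\rangle=\langle\nabla W,\nabla X\rangle$. So the equation and (5.4) imply
$$\tfrac12\langle\nabla W,\nabla X\rangle=\big\langle\kappa\xi-3\varepsilon g-\mathcal Q-\tfrac12\mathcal L_W\varphi,\ \mathcal B_0X\big\rangle .$$
By (3.1) and (3.3), the first entry on the right has $L^2(\mathcal T)$ norm $\lesssim|\kappa|+N^{-1}$. Take $X=\theta_1^2W$, and use (5.1) on $\operatorname{supp}d\theta_1$. Together with (A.4), this gives
$$\big\|\,|\nabla W|+\sigma^{-1}|W|\,\big\|_{L^2(\operatorname{supp}\theta)}\lesssim N^{-1}+|\kappa| . \tag{5.5}$$
The same bound holds for $\mathrm{Ric}(g)=\kappa\xi-3\varepsilon g-\frac12\mathcal L_Wg$.

Now $|\mathcal L_W\varphi|\lesssim N^{-1}(|\nabla W|+\sigma^{-1}|W|)$ on $\mathcal T$, and $\mathsf o$ is bounded in $L^2$. So (5.5) proves (5.3) for the term $\mathcal L_W\varphi$.

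For $\mathcal Q$, take $X=\theta\nabla u$. Then $|\mathcal B_0X-\theta\mathsf o|\le C$, and $\int_{\mathcal T}|\mathcal Q|\,dv\lesssim N^{-2}$. So we may replace $\theta\mathsf o$ by $\mathcal B_0X$. By the second identity in (5.4), $\langle\mathcal Q,\mathcal B_0X\rangle=\langle\mathrm{Ric}(g),\mathcal B_0X\rangle$. Subtract the first identity in (5.4). Since $X=O(1)$ and $|\varphi|_2\lesssim N^{-1}$, we obtain
$$|\langle\mathcal Q,\mathcal B_0X\rangle|\lesssim N^{-1}\int_{\operatorname{supp}\theta}\sigma^{-1}|\mathrm{Ric}(g)|\,dv\lesssim N^{-1}\big(N^{-1}+|\kappa|\big),$$
by the Cauchy–Schwarz inequality and (3.1). This proves (5.3). ∎

For large $N$, therefore, $\kappa>0$ at $\varepsilon=\nu/N$ and $\kappa<0$ at $\varepsilon=3\nu/N$. So $\kappa$ vanishes for some $\varepsilon$, and necessarily $\varepsilon=(2\nu+o(1))/N$. By Lemma 2.1, the corresponding metric $g$ is Einstein.

Near the boundary, $\Omega^2g=g_\infty+\Omega^2h$. For $m\le2$, the euclidean derivatives of order $m$ of $\Omega^2h$ are bounded by a multiple of $\Omega^{5/2-m}$. Hence $g$ is Poincaré–Einstein with round conformal infinity. The bound on $h$ also gives the two rescaled limits in Theorem 1.3.

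### 5.3. Absence of Killing fields

**Proposition 5.3.** *For large $N$, the identity component $\mathcal H$ of the isometry group of $(M,g)$ is trivial.*

*Proof.* Suppose not, along a sequence $N\to\infty$. We pass to subsequences freely, and take equivariant Gromov–Hausdorff limits as in [9].

Fix a point $z_0\in Z$ at which the curvature is non-zero, and regard it as a point of $M$. We have $|\mathrm{Rm}(g)|\le C\sigma^{-2}$ everywhere. On the other hand $|\mathrm{Rm}(g)|\ge cN^2$ at $z_0$, and $|\mathrm{Rm}(g)|\ge cN^2\Lambda$ at each nut. Orbits of $\mathcal H$ are connected, and $|\mathrm{Rm}|$ is constant on them. So the orbit of $z_0$ lies in $\{|x|\le C/N\}$. The orbit of a nut lies in $\{\rho\le C/(N\sqrt\Lambda)\}$, and each component of this set contains just one nut.

Consider the continuous function
$$\mu(s)=s^{-1}\sup\{d(z,\phi z):\ \phi\in\mathcal H,\ d(z,z_0)\le s\}.$$

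First fix $s$. The spaces $(M,g,z_0)$ converge to $(\mathbb R^3/\pm1,\ A_\infty|dx|^2)$. Any limit of elements of $\mathcal H$ is an isometry of this space which fixes the origin and every point of $S/\pm1$. By Liouville's theorem it is induced by an orthogonal map, so it is the identity or the reflection in the plane of $S$. Since $\mathcal H$ is connected, the displacements of its elements on a given ball fill an interval starting at $0$. The limit group therefore cannot have order two, so it is trivial. Thus $\mu(s)\to0$ for each fixed $s$.

Next take $s=R/N$. A suitably normalized Killing field of $g$ converges, in the rescaled limit at $z_0$, to a non-zero Killing field of $Z$. By §1.4, this field generates the rotations about an axis. A quarter-turn moves some unit vector of the asymptotic cone $\mathbb R^3/\pm1$ by $\sqrt2$. So for each large fixed $R$, we have $\mu(R/N)\ge1$ once $N$ is large.

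Fix a small $\mu_0>0$. By a diagonal argument and continuity, there are $s_N\to0$ with $Ns_N\to\infty$ and $\mu(s_N)=\mu_0$. The spaces $(M,s_N^{-2}g,z_0)$ converge to the flat cone $\mathbb R^3/\pm1$. The groups $\mathcal H$ converge to a non-trivial subgroup of its isometry group $SO(3)$, which moves the unit ball by at most $\mu_0$. For small $\mu_0$ no such subgroup exists. ∎

The isometry group is thus discrete. It preserves the compact set on which $|\mathrm{Rm}|$ is maximal, so it is finite. Einstein metrics are real-analytic [3, Theorem 5.26], and $M$ is simply connected. By Nomizu's theorem [15], a Killing field on a connected open set extends to all of $M$. Since $g$ is complete, the extension generates a group of isometries [14, Chapter VI], and so it vanishes.

This completes the proof of Theorem 1.3. Theorem 1.1 follows on taking $Z=Z_0$ and $Z=Z_1$. ∎

## Appendix A. Estimates near the ring

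**Lemma A.1.** *Where $\rho\le\frac12$ and $p_j$ is a nearest point of $P$, the function $U_j=U-1/(2N|x-p_j|)$ satisfies*
$$U_j\asymp\log\frac2{\rho+N^{-1}},\qquad|\partial^mU_j|\le C_m(\rho+N^{-1})^{-m}\quad(m\ge1).$$
*In particular,*
$$\rho|\partial\log U|\le C\,\frac{\rho_0}\rho+C\Big(\log\frac2{\rho+N^{-1}}\Big)^{-1}. \tag{A.1}$$

*Proof.* For $0<|l|\le n/2$ we have $|x-p_{j+l}|\asymp\rho+|l|/N$. Summing over $l$ gives the first two estimates. For (A.1), treat $\rho\le N^{-1}$ and $\rho\ge N^{-1}$ separately. ∎

**Lemma A.2.** *Let $0<\gamma<1$. For a function $\phi$ and a 1-form $\beta$ in $H^1(\mathbb R^3)$, supported in $\{\rho\le\frac12\}$,*
$$\|\rho^{\gamma-1}\phi\|_{L^2}\le C_\gamma\|\rho^\gamma\partial\phi\|_{L^2},\qquad\|\rho^{\gamma-1}\beta\|_{L^2}\le C_\gamma\big\|\rho^\gamma(|\mathrm{div}\,\beta|+|\mathrm{curl}\,\beta|)\big\|_{L^2}. \tag{A.2}$$

*Proof.* Let $1<t<2$. Since $\rho\ge\mathrm{dist}(\cdot,S)$, the integral of $\rho^{-t}$ over a ball $B(x,s)$ is at most $Cs^{3-t}$. For $s\le\rho(x)/2$, it is at most $Cs^3\rho(x)^{-t}$. Summing over dyadic $s$ gives
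$$\int|x-x'|^{-2}\rho(x')^{-t}dx'\le C_t\,\rho(x)^{1-t}.$$
Use this with $t=1+\gamma$ and $t=2-\gamma$. Schur's test, with test function $\rho^{-1}$, shows that the kernel $\rho(x)^{\gamma-1}|x-x'|^{-2}\rho(x')^{-\gamma}$ defines a bounded operator on $L^2$.

Finally, $|\phi|$ is bounded by the convolution of $C|x|^{-2}$ with $|\partial\phi|$. Likewise $|\beta|$ is bounded by its convolution with $|\mathrm{div}\,\beta|+|\mathrm{curl}\,\beta|$. ∎

For a tensor $f$ on the total space of $g(V,U)$, let $\hat f(x)$ be the root mean square of $|f|$ on the fibre over $x$. Kato's inequality gives $\int|\partial\hat f|^2dx\le\int|\nabla f|^2\,V\,dx$. For compactly supported $f$, the euclidean Hardy inequality then gives
$$\int|x|^{-2}|f|^2dx\le4\int|\nabla f|^2\,V\,dx . \tag{A.3}$$
If $f$ is supported in $\{\rho\le\frac12\}$, the first inequality in (A.2), with $\gamma$ arbitrarily small, gives
$$\int\sigma^{-2}|f|^2dv\lesssim\int|\nabla f|^2dv . \tag{A.4}$$
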